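\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Zq}{\mathbb{Z}_q}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\csp}{\textsf{MAX $k$-CSP}}
\newcommand{\maxcut}{\textsf{MAX-CUT}}
\DeclareMathOperator{\opt}{OPT}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator*{\argmax}{argmax}

\title{Lifting Basic LP Gaps to Polynomially Many\\ Sherali--Adams Levels: A Short Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ghosh and Tulsiani proved that, for every constraint satisfaction problem, an integrality gap for the basic linear programming relaxation yields essentially the same gap for $\Omega(\log N/\log\log N)$ levels of the Sherali--Adams hierarchy on $N$ variables. We give a short, self-contained proof of this theorem. It also raises the number of levels to $N^{\Omega(1)}$.

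The proof writes a rational LP solution as an integral assignment to a finite lift of the instance. Each variable then selects one of its copies in the lift by comparing correlated Gaussians. The only structural property of the instance that is used is its girth.
\end{abstract}

\section{Background and Results}

Fix a predicate $f:\Zq^k\to\{0,1\}$. In the problem $\csp(f)$ we are given a list of constraints, each of which applies $f$ to $k$ variables shifted by constants. The aim is to satisfy as many of them as possible. Write $\opt(\Phi)$ for the largest fraction that can be satisfied in an instance $\Phi$. We call $\Phi$ a \emph{$(c,s)$ integrality gap instance} for a relaxation if the relaxation has value at least $c$ on $\Phi$, while $\opt(\Phi)<s$.

The first gaps for the Sherali--Adams hierarchy concerned particular predicates. For \maxcut, de la Vega and Kenyon-Mathieu~\cite{dlVK} showed that a gap close to $2$ survives every constant number of levels. Charikar, Makarychev and Makarychev~\cite{CMM09} showed that it survives $N^{\Omega(1)}$ levels. Such gaps also give lower bounds for general LP extended formulations, by the work of Chan et al.~\cite{CLRS} and of Kothari, Meka and Raghavendra~\cite{KMR}.

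Ghosh and Tulsiani~\cite{GT} found a statement that covers all predicates: a $(c,s)$ gap for the basic LP gives, for every $\eps>0$ and infinitely many $N$, a $(c-\eps,s+\eps)$ gap on $N$ variables for $\Omega(\log N/\log\log N)$ levels. This is the main theorem on CSPs in Ghosh's thesis~\cite[Chapter~2]{Ghosh}, and it is the theorem we reprove. Recent work still quotes it with this number of levels~\cite{STV}, and we know of no other proof.

\paragraph{Comparison with the proof of Ghosh and Tulsiani.}
Their argument first shows that a random instance can be pruned to have bounded degree, large girth and local sparsity. It deduces path decomposability using~\cite{ABLT}, and invokes the embedding theorem of~\cite{CMM07,CMM09}. It then turns the embeddings into consistent low-diameter partitions using~\cite{CCGGP}, and finally propagates the LP solution along a tree in each part. The partitioning step is what restricts the number of levels.

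We use essentially the same random instance, but need only its girth. The other steps are replaced by two short lemmas (Lemmas~\ref{lem:lift} and~\ref{lem:psd}) and a rounding rule. The outside facts we use are the inequalities of Markov and Hoeffding, the rationality of LP optima, and the fact that each positive semidefinite matrix is the covariance of a unique centered Gaussian law.

\paragraph{Other related work.}
Several ingredients are borrowed. Obtaining consistent local distributions by Gaussian rounding of a locally positive semidefinite kernel is the method of~\cite{CMM09}. The exponentially decaying kernel, its diagonal correction, and its analysis through random edge cuts go back to~\cite{CMM07,CMM09}. Our Lemma~\ref{lem:psd} is a variant of their embedding theorem in which plain percolation suffices. Lee~\cite{Lee} earlier adapted their method to a generalization of \textsf{MAX-DICUT}.

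The correspondence between rational LP solutions and assignments to finite lifts is known from the work of Koetter and Vontobel on decoding~\cite{KV,Vontobel}. Rounding by the largest of several Gaussians appears in Frieze and Jerrum~\cite{FJ}, and deleting short cycles is the method of Erd\H{o}s~\cite{Erdos}. The new step is to apply the Gaussian rounding to the lift, where it works for every predicate.

\subsubsection*{Our results}

\begin{theorem}\label{thm:main}
Let $f:\Zq^k\to\{0,1\}$ be a predicate, and suppose that $\Phi_0$ is a $(c,s)$ integrality gap instance for the basic LP of $\csp(f)$. For each $\eps>0$ there is $\delta=\delta(\Phi_0,\eps)>0$ such that, for all sufficiently large $N$, the level-$\lfloor N^{\delta}\rfloor$ Sherali--Adams relaxation has a $(c-\eps,s+\eps)$ integrality gap instance with $N$ variables.
\end{theorem}

A solution at one level restricts to a solution of the same value at any lower level that is at least $k$. So Theorem~\ref{thm:main} contains the theorem of~\cite{GT,Ghosh}, where the constant also depends on $\Phi_0$ and $\eps$.

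The exponent $\delta$ cannot be an absolute constant. Large cliques have a gap close to $2$ for the basic LP of \maxcut, and our construction turns them into \maxcut\ instances. On the other hand, Hopkins, Schramm and Trevisan~\cite[Theorem~1.1]{HST} show that for each $\alpha>0$ there is $\eps'>0$ such that $N^\alpha$ levels approximate \maxcut\ within $1/2+\eps'$.

We derive Theorem~\ref{thm:main} from a statement about all instances of large girth. Call a basic LP solution \emph{$M$-integral} if all its probabilities are multiples of $1/M$.

\begin{theorem}\label{thm:girth}
For all positive integers $k,M$ and all $\eps>0$, there are $\lambda>1$ and $L_0$ with the following property. Let $L\ge L_0$ be an integer, and let $\Phi$ be an instance of $\csp(f)$ whose incidence graph has girth greater than $2L$. If $\Phi$ has an $M$-integral basic LP solution of value at least $c$, then it has a level-$\lfloor\lambda^L\rfloor$ Sherali--Adams solution of value at least $c-\eps$.
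\end{theorem}

A consequence for extended formulations is given in Section~\ref{sec:ef}.

\section{Preliminaries on CSPs and Their Relaxations}

\subsection{Instances}

We write $[n]=\{1,\dots,n\}$. An instance $\Phi$ has a set $V$ of variables and a nonempty list of constraints $f(v_1+b_1,\dots,v_k+b_k)$, where $v_1,\dots,v_k\in V$ and $b_1,\dots,b_k\in\Zq$. For a constraint $C$, let $S_C\subseteq V$ be the set of its variables. We regard $C$ as a function $\Zq^{S_C}\to\{0,1\}$, so it does not matter whether a variable may be repeated within a constraint.

\subsection{The Two Relaxations}

A solution to the \emph{basic LP} consists of a distribution $\mu_v$ on $\Zq$ for each variable $v$, and a distribution $\mu_C$ on $\Zq^{S_C}$ for each constraint $C$. For every $v\in S_C$, the marginal of $\mu_C$ on $v$ must be $\mu_v$. The value of the solution is
\[
  \E_{C\in\Phi}\ \E_{\alpha\sim\mu_C}\,[C(\alpha)] .
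\]
(In~\cite{GT,Ghosh}, constraints on the same set of variables share one distribution. Such a solution is also a solution in our sense, so Theorem~\ref{thm:main} covers that convention.) This LP is feasible and bounded and has rational coefficients. Hence it has an optimal solution that is $M$-integral for some $M$.

For $t\ge k$, a \emph{level-$t$ Sherali--Adams solution} consists of a distribution $\D_S$ on $\Zq^S$ for each $S\subseteq V$ with $|S|\le t$. Whenever $S'\subseteq S$, the marginal of $\D_S$ on $S'$ must be $\D_{S'}$. Its value is given by the formula above, with $\D_{S_C}$ in place of $\mu_C$.

\subsubsection*{Proof Overview and Techniques}

\paragraph{From LP solutions to lifts.}
Given an $M$-integral solution, make $M$ copies of each variable and each constraint. Label the copies with values in the proportions that the solution prescribes. Since the marginals agree, the copies of a constraint can be matched to the copies of each of its variables so that the labels agree. It now suffices for each variable to choose one of its copies, in such a way that the variables of a constraint usually choose the neighbors of a single, uniformly random copy of that constraint.

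\paragraph{Local distributions from Gaussians.}
Attach a Gaussian to each copy, with covariances that decay slowly with distance in the lift. Each variable chooses its copy with the largest Gaussian. Matched copies carry nearly equal Gaussians, so they tend to be chosen together. Consistency is automatic, because a marginal of a Gaussian vector is determined by the corresponding submatrix of the covariance. The one thing to check is that the proposed covariance is positive semidefinite on small sets. We do this by comparing it with connection probabilities in percolation.

\section{Incidence Graphs and Their Lifts}

The \emph{incidence graph} $G$ of $\Phi$ is the bipartite graph that joins each constraint $C$ in the list to the variables in $S_C$. The \emph{girth} of a graph is the length of its shortest cycle, or $\infty$ if there is none. Paths have no repeated vertices.

\begin{lemma}\label{lem:lift}
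Let $L\ge2$. Suppose that the incidence graph $G$ of $\Phi$ has girth greater than $2L$, and let $\mu$ be an $M$-integral basic LP solution. Then there are a graph $\tG$ of girth greater than $2L$ whose vertex set contains $V\times[M]$, maps $a_v:[M]\to\Zq$ for $v\in V$, and permutations $\pi_{C,v}$ of $[M]$ for $v\in S_C$, such that for every constraint $C$:
\begin{itemize}
\item[(a)] If $j$ is uniform in $[M]$, then $\big(a_v(\pi_{C,v}(j))\big)_{v\in S_C}$ has distribution $\mu_C$.
\item[(b)] For $v,w\in S_C$, the distance in $\tG$ between $(v,\pi_{C,v}(j))$ and $(w,\pi_{C,w}(j'))$ is $2$ if $j=j'$ and $v\ne w$. It is greater than $L$ if $j\ne j'$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\mu_v$ as the distribution of a uniform entry of a list $a_v(1),\dots,a_v(M)$. Likewise, write $\mu_C$ as the distribution of a uniform entry of a list $\alpha_1,\dots,\alpha_M\in\Zq^{S_C}$. For $v\in S_C$, the marginal condition says that $\alpha_1(v),\dots,\alpha_M(v)$ is a rearrangement of $a_v(1),\dots,a_v(M)$. So there is a permutation $\pi_{C,v}$ with $a_v(\pi_{C,v}(j))=\alpha_j(v)$ for all $j$. This gives (a).

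Let $\tG$ be the bipartite graph on $V(G)\times[M]$ that joins $(C,j)$ to $(v,\pi_{C,v}(j))$ for all $C$, $j$ and $v\in S_C$. Under the projection to $G$, distinct neighbors of a vertex have distinct images. Hence every path or cycle in $\tG$ projects to a walk that never immediately reverses a step. If such a walk has positive length and ends where it began, it contains a cycle, so its length exceeds $2L$. It follows that $\tG$ has girth greater than $2L$, and that $(C,j)$ and $(C,j')$ are at distance greater than $2L$ when $j\neq j'$.

The two vertices in (b) are adjacent to $(C,j)$ and $(C,j')$ respectively. If $j=j'$ and $v\ne w$, their distance is therefore $2$. If $j\neq j'$, it exceeds $2L-2\ge L$.
\end{proof}

\section{Local Positive Semidefiniteness from Girth}

Let $L\geq1$ be an integer and let $0<\rho<1$. For a graph with shortest-path distance $d$, define
\begin{equation}\label{eq:Q}
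  Q(x,y)=\begin{cases}\rho^{\,d(x,y)}&\text{if } d(x,y)\le L,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
For a set $T$ of vertices, $Q_T$ denotes the principal submatrix of $Q$ indexed by $T$.

\begin{lemma}\label{lem:psd}
If the graph has girth greater than $2L$ and $|T|=r$, then every eigenvalue of $Q_T$ is at least $-r^3L\rho^L$.
\end{lemma}

\begin{proof}
Call a path \emph{short} if its length is at most $L$. By the girth assumption, any two vertices are joined by at most one short path. Let $H$ be the subgraph formed by $T$ and all short paths with both ends in $T$. It has at most $r+\binom r2(L-1)\le r^2L$ vertices.

Keep each edge of $H$ independently with probability $\rho$. For $x,y\in T$, let $P(x,y)$ be the probability that $x$ and $y$ lie in the same component of the resulting graph. The matrix $P$ is positive semidefinite, because it is an average of block-diagonal matrices with all-ones blocks.

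Now $Q(x,y)$ is exactly the probability that $x$ and $y$ are joined by a surviving short path. If they are joined only by longer surviving paths, then some path of length exactly $L$ starting at $x$ survives. Such a path is determined by its other end, so $H$ contains at most $r^2L$ of them. Each survives with probability $\rho^L$. Therefore
\[
  0\le P(x,y)-Q(x,y)\le r^2L\rho^L\qquad\text{for all }x,y\in T.
\]
So the $r\times r$ matrix $P-Q_T$ has operator norm at most $r^3L\rho^L$, and the lemma follows.
\end{proof}

\section{Constructing the Sherali--Adams Gaps}

\subsection{Gaps from the Basic LP}

Let $\Phi_0$ have variable set $[n_0]$ and $m_0$ constraints. Given $\eps>0$, fix an integer $\gamma\ge2$ with $\gamma m_0\eps^2/2\ge n_0\ln q+1$. As in~\cite{GT}, which builds on~\cite{KTW}, we use $\Phi_0$ as a template for a random instance $\Phi'$ on $N$ variables.
\begin{enumerate}
\item Put $n=\lfloor N/n_0\rfloor$, and take disjoint sets $X_1,\dots,X_{n_0}$ of $n$ variables each. The remaining variables will appear in no constraint.
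\item Make $\gamma n$ copies of each constraint $C_0$ of $\Phi_0$. In each copy, replace every variable $i\in S_{C_0}$ by a uniformly random element of $X_i$. All these choices are independent.
\end{enumerate}
Thus $\Phi'$ has $m=\gamma m_0n$ constraints. Set $\Delta=k\gamma m_0\geq 2$ and $L=\lfloor \ln n/(2\ln\Delta)\rfloor$.

\subsubsection*{Soundness and girth}

\begin{lemma}\label{lem:instance}
For large $N$, the following both hold with positive probability: $\opt(\Phi')\le\opt(\Phi_0)+\eps/2$, and the incidence graph of $\Phi'$ has at most $4\sqrt n$ cycles of length at most $2L$.
\end{lemma}

\begin{proof}
Fix an assignment $\sigma$ to $X_1\cup\dots\cup X_{n_0}$. It defines a random assignment to $\Phi_0$, in which each $i$ independently receives the value of $\sigma$ at a uniform element of $X_i$. The expected fraction of $\Phi'$ that $\sigma$ satisfies equals the expected fraction of $\Phi_0$ that this random assignment satisfies. So it is at most $\opt(\Phi_0)$. By Hoeffding's inequality and a union bound over $\sigma$, the first property fails with probability at most
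\[
  q^{n_0n}\exp(-m\eps^2/2)\le e^{-n}.
\]

A cycle of length $2\ell$, with $\ell\ge2$, passes through distinct constraints $C_1,\dots,C_\ell$. Here $C_h$ and $C_{h+1}$ chose the same element of some set $X_{i_h}$, with indices taken modulo $\ell$. A constraint has at most one variable in each $X_i$, so $i_{h-1}\ne i_h$. There are at most $(mk)^\ell$ such sequences $(C_h,i_h)_{h\in[\ell]}$. For each of them, the $\ell$ required coincidences involve disjoint pairs of independent choices, so they all occur with probability $n^{-\ell}$. The expected number of cycles of length at most $2L$ is therefore at most
\[
  \sum_{\ell=2}^{L}(mk/n)^\ell=\sum_{\ell=2}^L\Delta^\ell\le2\Delta^L\le2\sqrt n .
\]
By Markov's inequality, the second property fails with probability at most $1/2$. Since $e^{-n}+1/2<1$, the lemma follows.
\end{proof}

\subsubsection*{Completeness}

The next proof is independent of the random construction. It applies to any instance that meets the hypotheses of Theorem~\ref{thm:girth}.

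\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Ties in $\argmax$ are broken in favor of the smallest index. Let $Z,W$ be independent standard Gaussian vectors in $\R^M$. Choose $\eta\in(0,1)$, depending only on $k,M,\eps$, so that
\begin{equation}\label{eq:eta}
  \Pr\Big[\argmax_j\big(\sqrt{1-\eta}\,Z_j+\sqrt{2\eta}\,W_j\big)\ne\argmax_j Z_j\Big]\le\frac{\eps}{k}.
\end{equation}
This is possible because $Z$ almost surely has a unique largest coordinate, so the probability tends to $0$ with $\eta$. Put
\[
  \rho=\sqrt{1-\eta},\qquad \lambda=\rho^{-1/4},\qquad t=\lfloor\lambda^L\rfloor .
\]
Choose $L_0\ge2$ so that $t\ge k$ and $M^3L\rho^{L/4}\le\eta$ for all $L\ge L_0$. Then $(Mt)^3L\rho^L\le\eta$.

Apply Lemma~\ref{lem:lift} to the given solution $\mu$, and let $Q$ be the matrix~\eqref{eq:Q} of the graph $\tG$. For $S\subseteq V$ with $|S|\le t$, Lemma~\ref{lem:psd} shows that $Q_{S\times[M]}+\eta I$ is positive semidefinite. Let $\D_S$ be the distribution of the following assignment.
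\begin{enumerate}
\item Sample a centered Gaussian vector $(g_{v,j})_{v\in S,\,j\in[M]}$ with covariance $Q_{S\times[M]}+\eta I$.
\item Give each $v\in S$ the value $a_v(J_v)$, where $J_v=\argmax_j g_{v,j}$.
\end{enumerate}
If $S'\subseteq S$, then the restriction of $g$ to $S'\times[M]$ is a centered Gaussian vector with covariance $Q_{S'\times[M]}+\eta I$. The values given to $S'$ depend only on this restriction. Hence the marginal of $\D_S$ on $S'$ is $\D_{S'}$, and we have a level-$t$ solution.

To bound its value, fix a constraint $C$ and take $S=S_C$. By Lemma~\ref{lem:lift}(b), the covariance of $g_{v,\pi_{C,v}(j)}$ and $g_{w,\pi_{C,w}(j')}$ is
\[
  \begin{cases}
    1+\eta&\text{if } j=j' \text{ and } v=w,\\
    \rho^2=1-\eta&\text{if } j=j'\text{ and } v\ne w,\\
    0&\text{if } j\ne j'.
  \end{cases}
\]
We may therefore generate $g$ from independent standard Gaussians $Z_j$ and $W_{v,j}$ by setting
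\[
  g_{v,\pi_{C,v}(j)}=\sqrt{1-\eta}\,Z_j+\sqrt{2\eta}\,W_{v,j}.
\]
Let $J=\argmax_jZ_j$, which is uniform in $[M]$. By~\eqref{eq:eta} and a union bound, with probability at least $1-\eps$ we have $J_v=\pi_{C,v}(J)$ for all $v\in S_C$. On this event the sampled assignment equals $\big(a_v(\pi_{C,v}(J))\big)_{v\in S_C}$. By Lemma~\ref{lem:lift}(a), this last tuple has (unconditional) distribution $\mu_C$. Thus
\[
  \E_{\alpha\sim\D_{S_C}}[C(\alpha)]\ \ge\ \E_{\alpha\sim\mu_C}[C(\alpha)]-\eps ,
\]
and averaging over $C$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an $M$-integral basic LP solution $\mu$ for $\Phi_0$ of value at least $c$. Note that $M$ does not depend on $N$. Take $\Phi'$ as in Lemma~\ref{lem:instance}. Give each variable of $X_i$ the distribution $\mu_i$, each copy of $C_0$ the distribution $\mu_{C_0}$, and each unused variable a point mass. This is an $M$-integral solution for $\Phi'$. Its value is at least $c$, because all constraints of $\Phi_0$ have equally many copies.

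Obtain $\Phi$ from $\Phi'$ by deleting one constraint from each cycle of length at most $2L$. The incidence graph of $\Phi$ has girth greater than $2L$. At most a $4\sqrt n/m=o(1)$ fraction of the constraints is deleted, so the value of every assignment and every LP solution changes by $o(1)$. For large $N$ we therefore have
\[
  \opt(\Phi)\le\opt(\Phi_0)+\eps/2+o(1)<s+\eps,
\]
and $\Phi$ has an $M$-integral basic LP solution of value at least $c-\eps/2$.

Apply Theorem~\ref{thm:girth} with $\eps/2$ in place of $\eps$. For large $N$ it gives a level-$\lfloor\lambda^L\rfloor$ solution of value at least $c-\eps$, where $\lambda>1$ does not depend on $N$. Also $L\ge\ln N/(3\ln\Delta)$ for large $N$. Hence $\lambda^L\ge N^\delta$ with $\delta=\ln\lambda/(3\ln\Delta)>0$.
\end{proof}

\subsection{Consequences for Extended Formulations}\label{sec:ef}

Here we take $q=2$, which is the setting of~\cite{KMR}, and use that paper's notions of an LP relaxation and its size. A relaxation \emph{achieves a $(c,s)$-approximation} if its value is at most $c$ on every instance with $\opt\le s$.

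\begin{theorem}[{\cite[Theorem~1.2]{KMR}}]\label{thm:kmr}
There are constants $0<h<H$ with the following property, for every function $t:\mathbb N\to\mathbb N$. If $t(n)$ levels of the Sherali--Adams hierarchy fail to achieve a $(c,s)$-approximation for a Boolean CSP on $n$ variables, then so does every LP relaxation of size at most $n^{h\,t(n)}$ for that CSP on $n^H$ variables.
\end{theorem}

\begin{corollary}
Suppose that $q=2$ and that the basic LP of $\csp(f)$ has a $(c,s)$ integrality gap instance. For each $\eps>0$ there is $\delta'>0$ such that, for infinitely many $N$, every LP relaxation of size at most $\exp(N^{\delta'})$ on $N$ variables has a $(c-\eps,s+\eps)$ integrality gap instance.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\eps/2$ in place of $\eps$. For large $n$, it shows that $\lfloor n^\delta\rfloor$ levels fail to achieve a $(c-\eps,s+\eps/2)$-approximation on $n$ variables. Now use Theorem~\ref{thm:kmr} with $N=n^H$, and take $\delta'=\delta/(2H)$.
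\end{proof}

\end{document}
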